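\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Bb}{\mathfrak B}
\newcommand{\Cc}{\mathfrak C}
\newcommand{\Dd}{\mathfrak D}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Mm}{\mathbf M}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Bp}{\mathbf B_+}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ii}{\mathfrak i}
\newcommand{\pos}[1]{\langle #1^{d-1}\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
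\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Birational boundedness and volumes of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that log canonical adjoint foliated structures of general type, of fixed dimension and bounded adjoint volume, are log birationally bounded. Nothing is assumed about the rank or the leaves. This removes the hypothesis of algebraic integrability from a theorem of Cascini, Liu, Spicer and Svaldi.

We then show that the adjoint volumes satisfy the descending chain condition when the parameter stays away from $1$, and that the canonical models of klt structures with fixed parameter and volume form a bounded family. Both results apply to stable families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\mathbb C$.

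\subsection*{Background}
The boundedness theory of varieties of general type has three stages \cite{HMX13,HMX14,HMX18}. An upper bound for the volume gives birational boundedness. The volumes satisfy the descending chain condition (DCC). Finally, canonical models of a given volume are bounded.

For the canonical class of a foliation $\Ff$, effective birationality and boundedness already fail on surfaces \cite{Lu25,Pas24}. The remedy, which goes back to \cite{PS19,SS23}, is to mix $K_\Ff$ with $K_X$. In the notation of \cite{CLSS26}, one considers structures $\Bb=(X,\Ff,B)(t)$, where $X$ is normal and projective, $B$ is a boundary, $t\in[0,1)$, and
\[
K_\Bb=t(K_\Ff+B^{\rm ninv})+(1-t)(K_X+B).
\]
Here $B^{\rm ninv}$ is the non-invariant part of $B$. The singularities of $\Bb$ are defined by the discrepancies of $K_\Bb$; see Section~\ref{sec:prelim}.

\subsection{Birational boundedness of foliations}
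Cascini, Liu, Spicer and Svaldi carried out the first stage for algebraically integrable foliations \cite[Theorem~B]{CLSS26}. Our first theorem does so for all foliations.

\begin{alphthm}[Birational boundedness]\label{thm:A}
Fix a positive integer $d$, a DCC set $\Gamma\subset[0,1]$ and a real number $C>0$. The lc structures $\Bb=(X,\Ff,B)(t)$ of dimension $d$ such that $t\in\Gamma\cap(0,1)$, the coefficients of $B$ lie in $\Gamma$, and
\[
0<\vol\Big(\frac1{1-t}K_\Bb\Big)\le C
\]
are log birationally bounded.
\end{alphthm}

The conclusion means that there is a bounded family of triples $(Z,\Gg,D)$ such that each $(X,\Ff)$ is birational to some $(Z,\Gg)$, with $D$ containing the transform of $B$ and all divisors exceptional over $X$.

This statement is expected in \cite[Remark~13.1]{CLSS26}, where two obstacles are named. Foliated log resolutions are not available in high dimension, and adjunction to an invariant divisor does not preserve log canonicity \cite[Example~3.20]{CS25}. On surfaces, boundedness theorems without algebraic integrability are due to Spicer--Svaldi \cite{SS23} and Chen--Zhu \cite{CZ26}. On threefolds, Mascharak--Vassiliadis \cite{MV26} have established the adjoint minimal model program in corank one.

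\subsection{Volumes and canonical models}
The next two theorems are the second and third stages. To our knowledge they are new in higher dimension even for algebraically integrable foliations, where a positive lower bound for the volume was known \cite[Theorem~2.3]{CLSS26}.

\begin{alphthm}[DCC for volumes]\label{thm:B}
Fix $d$, a DCC set $\Gamma\subset[0,1]$ and $t_0<1$. Let $\Bb=(X,\Ff,B)(t)$ range over the lc structures of dimension $d$ such that $t\in\Gamma\cap[0,t_0]$ and the coefficients of $B$ lie in $\Gamma$. Then the numbers $\vol\big(\frac1{1-t}K_\Bb\big)$ form a DCC set.
\end{alphthm}

\begin{alphthm}[Boundedness of canonical models]\label{thm:C}
Fix $d$, a DCC set $\Gamma\subset[0,1]$, $t\in(0,1)$ and $v,\epsilon>0$. Consider the structures $\Bb=(X,\Ff,B)(t)$ of dimension $d$, with the coefficients of $B$ in $\Gamma$, such that either
\begin{enumerate}
\item $\Bb$ is klt and $\vol(K_\Bb)=v$, or
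\item $\Gamma$ is finite, $\Bb$ is $\epsilon$-lc and $0<\vol(K_\Bb)\le v$.
\end{enumerate}
Then the ample models of the divisors $K_\Bb$ exist. With the induced foliations and the supports of the induced boundaries, they form a bounded family.
\end{alphthm}

For surfaces, statements of type (2) are \cite[Theorem~1.3]{SS23} and \cite[Corollary~1.3]{CZ26}. The latter also bounds models on which $K_\Bb$ is only nef and big.

\subsection{Stable families}
Let $X\to T$ be a stable family with $X$ normal and projective and $T$ smooth. Then $X$ and the foliation $\Ff$ by the fibres are lc, and $K_\Ff=K_{X/T}$; see the proof of \cite[Theorem~A]{CLSS26}. Theorems~\ref{thm:B} and~\ref{thm:C} therefore give the following.

\begin{alphcor}
Fix $d$ and $t\in(0,1)$. For such families with $\dim X=d$, the volumes of $tK_{X/T}+(1-t)K_X$ satisfy the DCC. If $X$ is klt and the volume is a fixed positive number, then the ample models of these divisors are bounded.
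\end{alphcor}

\section{Sketch of the proofs}

As in \cite{HMX14,CLSS26}, birational boundedness comes from a gap theorem: if $K_\Bb$ is big, it stays big when $B$ and $t$ are decreased by a uniform factor (Theorem~\ref{thm:gap}). We prove this by induction on the dimension, together with a gap theorem for log canonicity. These correspond to \cite[Theorems~8.5 and~5.1]{CLSS26}. Like that paper, we deduce the global statement from BAB by the two-ray game of M\textsuperscript{c}Kernan--Prokhorov \cite{MP04}. The two obstacles are handled as follows.

\subsection*{Adjunction}
Near a divisor $S=\{y=0\}$, the foliation is defined by a form $\alpha+d\log y\wedge\alpha'$. The usual restriction keeps only one of $\alpha|_S$ and $\alpha'|_S$. We keep both, and regard the result as an invariant foliation on $S\times\mathbb G_m$. For foliations of this kind, adjunction preserves log canonicity and the DCC property of coefficients.

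\subsection*{Models}
In place of a resolution theorem we use the following fact about log smooth pairs. If a component $S$ of $\lfloor B\rfloor$ is not in the negative part of $K_X+B$, then it is not in the negative part of $K_\Bb$, however singular $\Ff$ is. Once this is known for a parameter $t$, the classical MMP produces minimal models and lc models. Here we use the device from \cite{Cas24,Cas25} of writing $K_\Bb$ as the canonical class of a generalized pair, and a theorem of Xu \cite{Xu20}. These models in turn prove the fact for a larger parameter, through an inequality for the derivative of the volume. Thus the proof is also an induction on $t$.

\subsection*{Volumes}
For Theorems~\ref{thm:B} and~\ref{thm:C} we follow the plan of \cite{HMX13}. We reduce to toroidal divisors over a bounded family, and then use deformation invariance of the volume. Both steps need additional arguments. The foliation is not toroidal, and a toroidal divisor that is invariant on the generic fibre can be non-invariant on special fibres.

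\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:adj} treats positivity and adjunction. Sections~\ref{sec:models} and~\ref{sec:gap} contain the induction. Theorem~\ref{thm:A} is proved in Section~\ref{sec:bir}. Section~\ref{sec:fam} studies families, and Section~\ref{sec:dcc} proves Theorems~\ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:disc} records what is not proved here.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Varieties are normal and projective, apart from the families in Sections~\ref{sec:fam} and~\ref{sec:dcc}. Divisors have real coefficients. A variety is \emph{good} if it is $\Qq$-factorial and klt. A \emph{model} of $X$ is a birational morphism $Y\to X$. Bigness and pseudo-effectivity over a base refer to a very general fibre of the Stein factorization.

If $D$ is $\Rr$-Cartier, $\overline D$ is the associated b-divisor and $v(D)$ is its order along a valuation $v$. We identify a prime divisor $E$ over $X$ with $\operatorname{ord}_E$. Classical log discrepancies are written $A_X$ and $A_{X,\Delta}$.

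An \emph{extraction} of an exceptional divisor $E$ over a good variety $X$ is a good model whose only exceptional divisor is $E$. Then $-E$ is ample over $X$. An extraction exists if $E$ has log discrepancy $<1$ for some lc generalized pair on $X$ \cite[Corollary~1.4.3]{BCHM10}, \cite[Lemma~4.6]{BZ16}.

We write $\sigma_E(D)$ for Nakayama's asymptotic order of vanishing, with value $+\infty$ if $D$ is not pseudo-effective. The \emph{positive part} of a big divisor $D$ is the b-divisor $\Pp(D)$ with coefficients $E(D)-\sigma_E(D)$. Let $D$ be big on a good variety $X$ of dimension $d$. We use the following facts.
\begin{enumerate}
\item[(V1)] Let $F\ge0$. If $\Supp F\subset\Bp(D)$, then $\Pp(D+F)=\Pp(D)$. If $\vol(D-F)=\vol(D)$, then $\Pp(D-F)=\Pp(D)$. See \cite[Theorems~A and~B]{FKL16}.
\item[(V2)] The volume is $C^1$ on the big cone, with differential $d\pos D$. This class depends only on $\Pp(D)$. For rational $D$ it is the limit of $M^{d-1}$, where $mM$ is the mobile part of $|mD|$ on a resolution. For a prime divisor $S$, the number $\pos D\cdot S$ is the restricted volume, and it vanishes exactly when $S\subset\Bp(D)$. If $\Xi$ ranges over a compact set of classes on a fixed model, then
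\[
\vol(M+\eta\Xi)\ge M^d+d\eta\,M^{d-1}\cdot\Xi-O(\eta^2),
\]
uniformly for nef $M\le\overline D$ on models of $X$. See \cite[Theorems~A, B and Corollary~3.4]{BFJ09}.
\item[(V3)] Let $H_0$ be an ample $\Qq$-divisor with $D-H_0$ big, and let $\delta>0$. On some log resolution $\pi\colon Y\to X$ we have $\pi^*D=M+E$, where $M$ is nef, $M-\pi^*H_0$ is pseudo-effective, $E\ge0$ is supported in $\Bp(\pi^*D)$, and $P(E)\le\sigma_P(D)+\delta A_X(P)$ for every prime $P$ on $Y$. To see this, take a $\Qq$-divisor $D'$ with $D-D'$ ample and small. Let $mE$ be the fixed part of $|m\pi^*D'|$ for divisible $m\gg0$, and apply \cite[Theorem~11.2.21]{Laz04}.
\end{enumerate}

\subsection{Foliated structures}

\begin{defn}
A \emph{torus foliation} on $X$ is a $\Tt$-invariant foliation $\Ff$ on $X\times\Tt$, where $\Tt$ is an algebraic torus with coordinates $u_j$. If $\Tt$ is trivial, $\Ff$ is an \emph{ordinary} foliation.
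\end{defn}

Such an $\Ff$ is the kernel of a decomposable form $\omega=\sum_J\omega_J\wedge d\log u_J$, where the $\omega_J$ are rational forms on $X$. Let $E$ be a prime divisor over $X$, with coordinates $y,z_i$ at its general point and $E=\{y=0\}$. The \emph{logarithmic order} of a form along $E$ is the least order of its coefficients with respect to $d\log y$, $dz_i$, $d\log u_j$. Let $o(E)$ be the logarithmic order of $\omega$.

Reduce the coefficients of $y^{-o(E)}\omega$ modulo $y$, and regard $y$ as the coordinate of a new factor $\mathbb G_m$. This defines a torus foliation $\Ff_E$ on $E$. It is integrable because reducing logarithmic vector fields modulo $y$ preserves brackets.

Put $\epsilon(E)=1$ if the reduced form does not involve $d\log y$ after some substitution $u_j\mapsto y^{\rho_j}u_j$ with $\rho_j\in\Qq$. Equivalently, the substitution makes $E\times\Tt$ non-invariant. Otherwise put $\epsilon(E)=0$ and call $E$ \emph{invariant}. For ordinary foliations this is the usual notion.

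Call $E$ \emph{twisted} if $\epsilon(E)=1$ but $\rho=0$ does not work. Only finitely many divisors on a given model are twisted. Indeed, suppose $\epsilon(E)=1$ and $E$ meets the open set where $\Ff$ is regular and $\Ff\to T_X$ has constant rank. Some section of $\Ff$ reduces to $y\partial_y+\sum\rho_ju_j\partial_{u_j}$. Subtracting a section of $\Ff$ tangent to $\Tt$ and dividing by $y$ gives a section transverse to $E\times\Tt$.

\begin{defn}
A \emph{structure} $\Bb=(X,\Ff,B,\Mm)(t)$ consists of a torus foliation, a divisor $B=\sum b_PP$ with $b_P\in[0,1]$, a b-divisor $\Mm$ that descends to a nef divisor on some model, and $t\in[0,1)$. Fix a rational top form on $X$. Let $\kappa_0(E)$ be its logarithmic order along $E$ plus the coefficient of $E$ in $\Mm$. Put
\begin{gather*}
\kappa_t(E)=\kappa_0(E)-t\,o(E),\qquad e_t(E)=1-t+t\epsilon(E),\\
K_\Bb=\sum_{P\subset X}\big(\kappa_t(P)-e_t(P)(1-b_P)\big)P.
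\end{gather*}
If $K_\Bb$ is $\Rr$-Cartier, put $A_\Bb(E)=\kappa_t(E)-E(K_\Bb)$. We say that $\Bb$ is \emph{lc}, \emph{klt} or \emph{$\epsilon$-lc} if all $A_\Bb(E)$ are $\ge0$, $>0$ or $\ge\epsilon$. An \emph{lc place} is a divisor with $A_\Bb(E)=0$.
\end{defn}

For an ordinary foliation, $K_\Bb=t(K_\Ff+B^{\rm ninv})+(1-t)(K_X+B)+\Mm_X$, and these are the normalized foliated structures of \cite{CLSS26}. In general the same formula defines an integral divisor $K_\Ff$. The dimension of $\Bb$ is $\dim X$. We use the following notation.
\begin{itemize}
\item $\Bb(s)$ is $\Bb$ with parameter $s$. Here $s=1$ is allowed. $(\Bb,N)$ is $\Bb$ with $\overline N$ added to $\Mm$.
\item $\Bb'\le\Bb$ means that $B'\le B$, $t'\le t$ and $\Mm-\Mm'$ is nef.
\item $\Bb\in\Gamma$ means that $\Mm=0$ and that $t$ and the coefficients of $B$ lie in $\Gamma$. We always enlarge $\Gamma$ to contain $0$ and $1$. If $\Mm=0$, then $\Bb^s=(X,\Ff,sB)(st)$.
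\item For $\theta\in[0,1]$, $\theta\Bb$ is the structure with parameter $\theta t$, nef part $\theta\Mm$ and $K_{\theta\Bb}=(1-\theta)K_X+\theta K_\Bb$. It increases to $\Bb$ as $\theta\to1$.
\item If $Y$ is birational to $X$, then $\Bb_Y$ is the structure on $Y$ whose boundary $B_Y$ is the transform of $B$ plus the reduced sum of the divisors exceptional over $X$.
\end{itemize}

\subsection{Real valuations}
Suppose that $K_\Bb$ is $\Rr$-Cartier. A \emph{log resolution} of $\Bb$ is a log smooth model $(W,D)$ to which $\Mm$ descends, with $D$ reduced and containing $\Supp B_W$ and the twisted divisors. Let $\ii_W$ be the fractional ideal generated by the coefficients of $\omega$ in local bases of $\Omega_W^\bullet(\log D)$. The function
\[
a_W(v)=v(K_W+D+\Mm_W)-t\,v(\ii_W)-v(K_\Bb)
\]
is continuous on the space of real valuations. Where $\ii_W$ is invertible, it is the order along the divisor $\sum_{P\subset D}A_\Bb(P)P$.

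At the generic point of a divisor $E$, the pullback of $\Omega^1_W(\log D)$ has colength $A_{W,D}(E)$ in $\Omega^1(\log E)$. Hence
\begin{equation}\label{eq:exact}
A_\Bb(E)=a_W(E)+A_{W,D}(E)-t\big(o(E)-E(\ii_W)\big),\qquad 0\le o(E)-E(\ii_W)\le A_{W,D}(E).
\end{equation}
Let $(W',D')$ be a higher log resolution, with logarithmic Jacobian divisor $R$. Cramer's rule gives $\ii_W\Oo_{W'}(-R)\subset\ii_{W'}\subset\ii_W\Oo_{W'}$. So $a_{W'}(v)-a_W(v)$ lies between $(1-t)v(R)$ and $v(R)$. Recall that $A_{W,D}(v)=A_{W',D'}(v)+v(R)$ and $A_{W,D}(v)=\sup_{W'}v(R)$ \cite[\S5]{JM12}. Therefore $A_\Bb:=\sup_Wa_W$ is a lower semicontinuous extension of $A_\Bb$ to real valuations, and
\begin{equation}\label{eq:sandwich}
a_W+(1-t)A_{W,D}\le A_\Bb\le a_W+A_{W,D}.
\end{equation}
The left side increases with $(W,D)$. If $X$ is good, it is at least $(1-t)A_X(v)-v(G)$ for a fixed effective divisor $G$. In that case $|A_{\Bb(s)}|$ is also bounded by a constant times $A_X$, for $s\in[0,1]$.

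\section{Positivity and adjunction}\label{sec:adj}

\subsection{Positivity}
For ordinary foliations, versions of the next lemma are \cite[Theorem~5.1]{Cas25} and \cite[Lemma~5.3]{LX25}. It rests on two results of Campana--P\u aun \cite[\S\S3--4]{CP19}, both on smooth varieties. First, a foliation whose general leaf contains no positive-dimensional algebraic subvariety through its general point has pseudo-effective canonical class. Second, if $(V,\Delta)$ is log smooth and lc, $K_V+\Delta$ is pseudo-effective and $\mathcal H$ is induced by a fibration, then $K_{\mathcal H}+\Delta^{\rm hor}$ is pseudo-effective.

\begin{lem}\label{lem:pos}
If $\Bb$ is lc and $K_\Bb$ is pseudo-effective over $U$, then $K_{\Bb_Y(1)}$ is pseudo-effective over $U$ for every $\Qq$-factorial model $Y$.
\end{lem}

\begin{proof}
Add to $\Mm$ a small ample divisor and a large pullback from $U$. We may then assume that $U$ is a point, and also that $Y$ is a log resolution. After dividing $\Tt$ by a finite subgroup, the exponents $\rho_j$ of the twisted divisors of $Y$ are integers. They determine a $(\mathbb P^1)^{\dim\Tt}$-bundle $\widetilde Y\to Y$, equivariantly birational to $Y\times\Tt$, on which the preimage of a prime divisor $P$ is invariant exactly when $\epsilon(P)=0$. Take as boundary the pullback of $B_Y$ plus the toric boundary. This gives a structure $\Cc$ with an ordinary foliation, and $K_{\Cc(s)}$ is the pullback of $K_{\Bb_Y(s)}$ for all $s$.

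Let $\mathcal H\subset\Ff$ be the algebraic part. It is induced by an equivariant rational map $f$, and $\Ff=f^{-1}\Gg$ with $\Gg$ as in the first result above. On a flattening of $f$ over a smooth base, $\Ff/\mathcal H$ injects into $f^*\Gg$ in codimension one. So $K_\Ff-K_{\mathcal H}$ is pseudo-effective on every smooth model.

Resolve $f$ by an equivariant log resolution $V\to\widetilde Y$. The value of $\kappa_t$ at a $\Tt$-invariant valuation is its value at the restriction to $\mathbb C(X)$. Since $\Bb$ is lc, $K_{\Cc_V}$ is therefore at least the pullback of $K_\Bb$, and so it is pseudo-effective. On a general fibre of $f$ it agrees with $K_{\Cc_V(0)}$. Hence $K_{\Cc_V(0)}$ becomes big after adding a small ample divisor and a large pullback from the base of $f$. The second result shows that $K_{\mathcal H}+\Mm_V$ plus the horizontal boundary is pseudo-effective. Horizontal divisors are non-invariant unless $\mathcal H=0$, in which case there are none. Thus $K_{\Cc_V(1)}$ is pseudo-effective, and so is $K_{\Bb_Y(1)}$.
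\end{proof}

\begin{cor}\label{cor:mono}
Let $X$ be good and $\Bb'\le\Bb$. If $\Bb'$ is lc and $K_{\Bb'}$ is pseudo-effective over $U$, then so is $\frac1{1-t}K_\Bb-\frac1{1-t'}K_{\Bb'}$.
\end{cor}

\begin{proof}
Use $\frac1{1-t}K_\Bb=K_{\Bb(0)}+\frac t{1-t}K_{\Bb(1)}$ and Lemma~\ref{lem:pos} for $\Bb'$.
\end{proof}

\subsection{Adjunction}
Let $X$ be good and let $S$ be a component of $\lfloor B\rfloor$ with $(X,S)$ lc. Restrictions to $S$ are taken on its normalization. Choose the top form, $\omega$ and $\Mm$ in their classes so that all three have order zero along $S$, in the logarithmic sense for the forms. The residue of the top form, $\Ff_S$ and $\Mm|_S$ define a function $\kappa_t^S$. For a divisor $P$ over $S$, put $A^S_\Bb(P)=\kappa^S_t(P)-P(K_\Bb|_S)$.

\begin{lem}\label{lem:adj}
\begin{enumerate}
\item For each $P$ over $S$ there is a divisor $E$ over $X$ with $A^S_\Bb(P)=A_\Bb(E)$.
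\item For a prime divisor $P$ on $S$ there are integers $r\ge1$ and $k\le1$, independent of $B$, $\Mm$ and $t$, such that
\[
rA_\Bb^S(P)=(1-t)(1-\gamma)+tk-\beta.
\]
Here $\gamma$ is a fixed $\mathbb N$-linear combination of the invariant coefficients of $B$. Likewise $\beta$ is such a combination of the non-invariant ones, plus a non-negative contribution from $\Mm$. If $k=1$, then $\epsilon(P)=1$ and no invariant divisor other than the given branch of $S$ passes through $P$, so $\gamma=0$.
\item Suppose that $\Bb$ and $\Bb(0)$ are lc. Then $K_\Bb|_S=K_{\Bb|_S}$ for an lc structure $\Bb|_S$ with foliation $\Ff_S$. If $K_\Bb|_S$ is pseudo-effective over $U$, then so is $K_{\Bb(1)}|_S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a log resolution on which $S=\{y=0\}$ and $P=\{x=y=0\}$. Take for $E$ the monomial valuation with $E(x)=1$ and $E(y)\gg0$. For each of the finitely many coefficients $f$ involved, $E(f)=P(f|_S)$ if $f|_S\ne0$, and $E(f)$ is large otherwise.

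(2) At a general point of the image of $P$, the variety $X$ is a quasi-\'etale quotient of a smooth germ $X'$. The branches of the preimage of $S$ are smooth, since $(X,S)$ is lc. Let $S'=\{y=0\}$ be a branch with a divisor $P'$ over $P$, and let $r$ be the ramification index. Logarithmic orders are multiplied by $r$, so we may compute $rA^S_\Bb(P)$ on $X'$.

After multiplying the $u_j$ by rational powers of local equations, no divisor of $X'$ is twisted. Rescale $\omega$ so that $\omega=\alpha+d\log y\wedge\alpha'$, with $\alpha,\alpha'$ regular and free of $dy$, and with no common divisorial zero. The reduction of $\omega$ along $S'$ is regular. So its logarithmic order along $P'$ is an integer $1-k\ge0$. If the boundary is $S'$ and $\Mm=0$, the log discrepancy of $P'$ is $1-t+tk$. Every other branch $C$ of the boundary lowers it by $e_t(C)b_C\,P'(C|_{S'})$. The nef part lowers it by the negativity lemma. This gives the formula.

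If $k=1$, then $\alpha$ or $\alpha'$ has non-zero restriction to $P'\times\Tt$. Hence $\epsilon(P)=1$. Let $C\ne S'$ be a branch of a divisor through $P'$. On the normalization of $C\times\Tt$, the pullback of $\omega$ has logarithmic order zero along $P'$. In particular it is non-zero, so $C$ is not invariant.

(3) Define the coefficient $b_P$ by $e_t(P)(1-b_P)=A^S_\Bb(P)$. It is non-negative by (2), and $\Bb|_S$ is lc by (1). Since $\Bb(0)$ is lc, we have $\gamma\le1$. So (2) gives $A^S_{\Bb(1)}(P)\le0$ if $\epsilon(P)=0$, and $A^S_{\Bb(1)}(P)\le A^S_\Bb(P)$ in all cases. This says that $K_{\Bb(1)}|_S\ge K_{\Bb|_S(1)}$. Now apply Lemma~\ref{lem:pos}.
\end{proof}

\begin{lem}\label{lem:compare}
Let $X$ be good of dimension $d$.
\begin{enumerate}
\item If $\Bb$ is lc, then every $\Bb'\le\Bb$ is lc.
\item There is $\eta_d\in(0,1)$, depending only on $d$, such that $A_X(E)<\eta_d$ implies $A_\Bb(E)\le A_X(E)$ for every structure $\Bb$ on $X$.
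\end{enumerate}
\end{lem}

\begin{proof}
Let $\Cc$ be lc with parameter $0$, and let $E$ be an exceptional lc place. Apply Lemma~\ref{lem:adj}(3) on an extraction of $E$. It shows that $A_{\Cc(1)}(E)\,E|_E$ is pseudo-effective over $X$. Hence
\begin{equation}\label{eq:dagger}
A_{\Cc(1)}(E)\le0.
\end{equation}

(1) By linearity it suffices to show that $\Bb(0)$ is lc. Otherwise, for some $c<1$, the structure $\Cc=(X,\Ff,cB,c\Mm)(0)$ is lc and has an exceptional lc place $E$. Then $A_{\Bb(0)}(E)<0$, and $A_{\Bb(1)}(E)\le0$ by \eqref{eq:dagger}. So $A_\Bb(E)<0$, a contradiction.

(2) Let $\pi\colon Y\to X$ extract $E$. If $\eta_d$ is small, $(Y,E)$ is lc by the ACC for lc thresholds \cite[Theorem~1.1]{HMX14}. Apply \eqref{eq:dagger} with zero boundary and nef part $\pi^*H-A_X(E)E$, where $H$ is sufficiently ample. It gives $A_{(X,\Ff)(1)}(E)\le A_X(E)$, which implies the claim.
\end{proof}

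\begin{lem}\label{lem:dccadj}
For each DCC set $\Gamma$ there are a DCC set $\Gamma'$ and numbers $C,\tau_0>0$ with the following property. Let $X$ be good, $\Bb\in\Gamma$, $S$ a component of $\lfloor B\rfloor$, and $\tau\le\tau_0$. Let $\Bb'$ be $\Bb^{1-\tau}$ with the coefficient of $S$ restored to $1$. If $\Bb'$ is lc, then $K_\Bb|_S=K_{\Bb|_S}$ for a structure $\Bb|_S\in\Gamma'$, and
\[
\Bb|_S\ge\Bb'|_S\ge(\Bb|_S)^{1-C\tau}.
\]
\end{lem}

\begin{proof}
Put $s=1-\tau$. By Lemma~\ref{lem:adj}(2), the coefficient of $P$ is $1-(1-h)/r$, where
\[
h=\begin{cases}
\gamma+(\beta+t|k|)/(1-t)&\text{if }\epsilon(P)=0,\\
\beta&\text{if }k=1,\\
\beta+t|k|+t+\gamma-t\gamma&\text{if }\epsilon(P)=1\text{ and }k\le0.
\end{cases}
\]
Let $h'$ be the corresponding number for $\Bb'$. Then $h'\le1$. Also $s\gamma\le1$, because $\Bb'(0)$ is lc. The numbers $\beta,\gamma$ lie in a fixed DCC set, so $\gamma\le1$ if $\tau_0$ is small. Thus $h$ is non-decreasing in $\beta,\gamma,|k|,t$. It follows that $h$ lies in a fixed DCC set and that $h'\le h$.

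We have $h'\ge sh$, unless $\epsilon(P)=0$ and $\beta+t|k|>0$. In that case $h'\le1$ bounds $1-st$ from below, so $(1-t)/(1-st)=1-O(\tau)$. Hence $h'\ge(1-C\tau)h$ in all cases. By the DCC again, $h\le1$ if $\tau_0$ is small. The assertions follow.
\end{proof}

\section{Minimal models and log canonical models}\label{sec:models}

This section and the next form an induction on the dimension $d$. In this section we assume Proposition~\ref{prop:local} and Theorem~\ref{thm:gap} in dimension $d-1$, for all parameters. Consider the following statement in dimension $d$.

\medskip
\noindent$\mathrm N(t)$: \emph{Let $\Bb$ have parameter $t$, with $(X,B)$ log smooth and $\Mm$ descending to $X$. Let $S$ be a component of $\lfloor B\rfloor$. If $\sigma_S(K_{\Bb(0)})=0$, then $\sigma_S(K_\Bb)=0$.}
\medskip

The statement $\mathrm N(0)$ is trivial, and $\mathrm N(t)$ implies $\mathrm N(s)$ for $s\le t$ by convexity. Let $t^*$ be the supremum of the $t<1$ for which $\mathrm N(t)$ holds. We prove that $t^*=1$ in Theorem~\ref{thm:N}.

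\subsection{Minimal models}
A \emph{semi-ample model} of a big divisor $D$ on a good variety is a birational contraction to a good variety $W$ such that $D_W$ is semi-ample and $\overline{D_W}=\Pp(D)$. If $D=K_\Bb$, then $A_{\Bb_W}\ge A_\Bb$.

\begin{prop}\label{prop:mmp}
Assume $\mathrm N(t)$. Let $X$ be good and let $\Bb$ be lc with parameter $t$. Let $D=K_\Bb+H$ be big, where either $H$ is ample, or $H=0$ and $A_\Bb\ge\delta_0A_X$ for some $\delta_0>0$. Then $D$ has a semi-ample model. Moreover, in any finite-dimensional space of divisors, a neighbourhood of $D$ is covered by finitely many polytopes on each of which one model works for all divisors.
\end{prop}

\begin{proof}
The second case reduces to the first: write $K_\Bb$ as ample plus effective, and add a small multiple of this decomposition. In the first case, replace $\Bb$ by $\theta\Bb$ with $\theta$ near $1$ and adjust $H$. We may then assume $A_\Bb\ge\delta_0A_X$.

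For $\mu\gg0$ the divisor $H+\frac1{1+\mu}(K_\Bb-K_{\Bb(0)})$ is ample. Add it to the nef part. Then
\[
(1+\mu)D=K_{\Bb(0)}+\mu L,\qquad L=K_\Bb.
\]
As $\mu\to\infty$, $L$ tends to $D$. So we can fix $\mu$ and an ample $\Qq$-divisor $H_0$ with $L-H_0$ big and $K_X+\mu H_0$ ample. Write $\pi^*L=M+E$ as in (V3), with $\mu\delta<\delta_0$, on a log resolution $Y$ of all the data.

Let $\Theta$ have coefficient $1$ on the exceptional divisors and $\min\{1,b_P+\mu P(E)\}$ on the other prime divisors $P$. Put $\Cc=(Y,\Ff,\Theta,\Mm+\mu\overline M)(t)$. Then
\[
K_\Cc=(1+\mu)\pi^*L+F-\mu E.
\]
Here $F\ge0$ is supported in $\Bp(\pi^*L)$, and it has coefficient $A_\Bb(S)$ on each component $S$ of $\lfloor\Theta\rfloor$. By (V1),
\[
\sigma_S(K_\Cc)\ge(1+\mu)\sigma_S(L)+A_\Bb(S)-\mu S(E)>0.
\]
Let $\Lambda=K_{\Cc(0)}=K_Y+\Theta+\Mm_Y+\mu M$. It is big by the choice of $\mu$. By $\mathrm N(t)$, we have $\sigma_S(\Lambda)>0$ for every component $S$ of $\lfloor\Theta\rfloor$.

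The divisor $\Lambda-(1+\mu)\pi^*D$ is supported on $\lfloor\Theta\rfloor$, and its pushforward to $X$ is $\le0$. So for small $\delta'>0$ and all small $\Xi$, (V1) gives
\[
\Pp\big((1+\mu)D+\Xi\big)=\Pp\big(\Lambda-\delta'\lfloor\Theta\rfloor+\pi^*\Xi\big).
\]
Since $\Mm_Y+\mu M$ is nef and big, the divisor on the right is $\Rr$-linearly equivalent to the canonical divisor of a klt pair with big boundary. Existence and finiteness of log terminal models for such pairs \cite[Theorem~1.2, Corollary~1.1.5]{BCHM10} give the required models. They contract $\lfloor\Theta\rfloor$, so they are birational contractions of $X$.
\end{proof}

\begin{lem}\label{lem:relative}
In Proposition~\ref{prop:mmp}, let $N$ be the pullback of a very ample divisor by a morphism $X\to U$. If $\Mm-(2d+1)\overline N$ is nef, then every semi-ample model $W$ of $D$ maps to $U$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:compare}(1), $W$ is lc with the transforms of $2d+1$ general members of $|N|$ as boundary. At most $d$ of them pass through any point \cite[Theorem~18.22]{Kol92}. So the transform of $|N|$ is free.
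\end{proof}

\subsection{Log canonical places}
We use the following result of Xu \cite[\S3, proof of Theorem~1.1]{Xu20}. Let $\fa_\bullet$ be a graded sequence of ideals, primary to the maximal ideal of a klt local ring essentially of finite type, with finite lc threshold. Let $S_m$ be Koll\'ar components computing the thresholds of the $\fa_m$. Then a subsequence of $S_m/A(S_m)$ converges to a quasi-monomial valuation centred at the closed point.

\begin{prop}\label{prop:places}
Let $X$ be good, and let $\Bb$ be lc with $\Mm=0$ and $t<t^*$.
\begin{enumerate}
\item If $\Bb$ has no lc place, then $a_W+(1-t)A_{W,D}\ge\delta A_X$ for some log resolution and some $\delta>0$. In particular $A_\Bb\ge\delta A_X$.
\item There are finitely many lc places such that the centre of every lc place lies in the centre of one of them.
\item Every exceptional lc place has an extraction. If one exists, then some lc place $E$ has an extraction $Y$ with $(Y,E)$ plt.
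\end{enumerate}
\end{prop}

\begin{proof}
Fix $t^+\in(t,t^*)$.

\smallskip\noindent\textbf{Step 1.} Let $v$ be a real valuation with $A_\Bb(v)\le0$ whose centre $\xi$ has codimension at least two. Then $A_X(v)<\infty$. Let $\fa_m$ be the ideal sheaf $\{v\ge m\}$. Let $c_m/m$ be its lc threshold, taken either at $\xi$ for all $m$ or on the whole of $X$ for all $m$. Let $S_m$ be a divisor computing it, and let $w_m$ be the multiple of $S_m$ with $w_m(\fa_m)=m$. So $A_X(w_m)=c_m\le A_X(v)$.

Put $\theta_m=w_m(\fa_\bullet)\le1$. Then $w_m\ge\theta_mv$ on effective divisors. With $n=m+\lceil A_X(v)\rceil$, subadditivity of multiplier ideals (see \cite[\S5]{BJ20}) gives
\[
\Jac_X^{l-1}\cdot\fa_{ln}\subset\mathcal J(\fa_\bullet^n)^l\subset\fa_m^l.
\]
Hence $n\theta_m+w_m(\Jac_X)\ge m$. Since $A_X(w_m)$ is bounded, so is $w_m(\Jac_X)$, and $\theta_m\to1$. We claim that
\begin{equation}\label{eq:places}
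c_m-A_\Bb(w_m)\ge\theta_m\Big(c_m+\big(1-\tfrac t{t^+}\big)\big(A_X(v)-c_m\big)\Big).
\end{equation}
As $A_\Bb(w_m)\ge0$, this implies that $A_\Bb(w_m)\to0$ and $c_m\to A_X(v)$.

Retract $v$ to a high log resolution and lower its weights slightly to rational numbers. This gives divisorial valuations $v'\le v$, centred at $\xi$, with $A_X(v')$ and $v'(\fa_m)$ arbitrarily close to $A_X(v)$ and $v(\fa_m)$. We can also make $A_\Bb(v')$ arbitrarily small. This follows from \eqref{eq:sandwich}, because $a_W(v)\le0$ and $A_{W,D}(v)$ is small for high $W$.

Write $A_\Bb(w)=A_X(w)-t\ell(w)-w(\Delta)$, where $\ell(w)=o(w)-w(K_X-K_\Ff)$ and $\Delta=\sum e_t(P)b_PP$. Let $\pi\colon Y\to X$ be a log resolution of $\fa_m$ that contains $S_m$ and the divisor of $v'$. Let $\Cc$ be the structure on $Y$ with reduced exceptional boundary and nef part $\pi^*H-\frac{c_m}m\operatorname{div}(\fa_m\Oo_Y)$, with $H$ sufficiently ample. Then $K_{\Cc(s)}$ is the pullback of a very positive divisor plus
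\[
\sum_{E\text{ exceptional}}\Big(A_X(E)-s\ell(E)-\frac{c_m}mE(\fa_m)\Big)E.
\]
For $s=0$ the coefficient of $S_m$ is zero. Negative coefficients occur only on divisors whose centres do not contain the centre of $S_m$. So $\sigma_{S_m}(K_{\Cc(0)})=0$.

By $\mathrm N(t^+)$, there are effective divisors $\Rr$-linearly equivalent to $K_{\Cc(t^+)}$ with arbitrarily small coefficient on $S_m$. The pushforward $G'$ of such a divisor satisfies
\[
w_m(G')\le t^+\ell(w_m)+o(1),\qquad v'(G')\ge t^+\ell(v')+\frac{c_m}mv'(\fa_m)-A_X(v').
\]
Apply $w_m\ge\theta_mv'$ to the effective divisor $\frac t{t^+}G'+\Delta$, and let $v'$ tend to $v$. This proves \eqref{eq:places}.

\smallskip\noindent\textbf{Step 2.} We show that every non-trivial $v$ with $A_\Bb(v)\le0$ has the same centre $\xi$ as some lc place. This is clear in codimension one. Otherwise use Step~1 with the thresholds at $\xi$ and with Koll\'ar components $S_m$. By Xu's theorem and lower semicontinuity, $A_\Bb(w)\le0$ for a quasi-monomial $w$ centred at $\xi$.

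Choose $(W,D)$ on which $w$ is monomial. On monomial valuations, $A_\Bb=a_W$. This function is linear on the cones of a rational subdivision, and non-negative at rational points. So it vanishes on the cone that has $w$ in its relative interior. Any rational point of that relative interior gives the required lc place.

\smallskip\noindent\textbf{Step 3.} Take $G$ as after \eqref{eq:sandwich}. The set
\[
\mathcal K=\{v: v(G)=1,\ A_X(v)\le2/(1-t)\}
\]
is compact, since $A_X$ is lower semicontinuous and bounds each $|v(f)|$. If no multiple of $v$ lies in $\mathcal K$, the left side of \eqref{eq:sandwich} is at least $\frac{1-t}2A_X(v)$. Let $\mathcal K_0\subset\mathcal K$ be the compact subset where $A_\Bb\le0$.

If there is no lc place, $\mathcal K_0$ is empty by Step~2. The directed family of open sets $\{a_W>0\}$ then covers $\mathcal K$, which gives (1). In general, Step~2 shows that $\mathcal K_0$ is covered by the open sets $\{v:v(\mathcal I_Z)>0\}$, where $Z$ runs over the centres of lc places. This gives (2).

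For (3), let $E$ be an exceptional lc place, and use Step~1 with $v=E$ and the global thresholds. The log discrepancy of $E$ for the lc pair $(X,\fa_m^{c_m/m})$ tends to zero. So $E$ has an extraction $Y$. For divisible $m$ we then have $\fa_m\Oo_Y=\Oo_Y(-mE)$, so $\theta_m=1$. By \eqref{eq:places}, every lc place of $(X,\fa_m^{c_m/m})$ is an lc place of $\Bb$. One of them has a plt extraction: on a dlt modification of this pair, run the MMP over $X$ with the reduced exceptional divisor as boundary, and take the last step.
\end{proof}

\subsection{The local gap and log canonical models}

\begin{prop}\label{prop:local}
For each DCC set $\Gamma$ there is $\tau=\tau(d,\Gamma)>0$ with the following property. If $X$ is good, $\Bb\in\Gamma$, $t<t^*$ and $\Bb^{1-\tau}$ is lc, then $\Bb$ is lc.
\end{prop}

\begin{proof}
Suppose that $\Bb$ is not lc. Let $s\in[1-\tau,1)$ be maximal with $\Bb^s$ lc. By Proposition~\ref{prop:places}(1), $\Bb^s$ has an lc place, which must be exceptional. Choose one, $E$, with a plt extraction $Y$. Let $\Cc=\Bb_Y$ and $\Cc'=(\Bb^s)_Y$. Then $\Cc'$ is lc and $K_{\Cc'}\equiv_X0$.

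We check that $A_\Bb(E)<0$. The affine function $c\mapsto A_{\Bb^s(c)}(E)$ is non-negative at $0$ and vanishes at $st$, so it is non-positive at $t$. This suffices if $E(B)>0$. If $E(B)=0$, the function is positive at $0$, so it is negative at $t$. Hence $K_\Cc$ is ample over $X$.

By Lemma~\ref{lem:dccadj}, $\Cc|_E\in\Gamma'$ and $\Cc|_E\ge\Cc'|_E\ge(\Cc|_E)^{1-C\tau}$. A small $\Qq$-factorialization of $E$ is good. For small $\tau$, Lemma~\ref{lem:compare} and the proposition in dimension $d-1$ show that $\Cc|_E$ is lc. Theorem~\ref{thm:gap} in dimension $d-1$ then shows that $K_{\Cc'}|_E$ is big over $X$. This is impossible, since $E\to X$ has positive-dimensional fibres.
\end{proof}

\begin{prop}\label{prop:lcmodel}
Let $\Bb$ be any structure with $t<t^*$ or $t=0$. Every model of $X$ is dominated by a good model $Y$ such that $\Bb_Y$ is lc. If $(X,B)$ is log smooth and $\Mm=0$, we can choose $Y\to X$ to be an isomorphism over any given open set on which $\Bb$ is lc.
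\end{prop}

\begin{proof}
After passing to a log resolution we may assume that $(X,B)$ is log smooth, $\Mm=0$ and $t>0$. Take $\tau$ from Proposition~\ref{prop:local} for the set consisting of $t$ and the coefficients of $B$. Consider the good models $Y$ that are isomorphic to $X$ over the given open set, and the structures
\[
\Cc(Y,c)=(Y,\Ff,(1-\tau)B_Y)(c),\qquad 0\le c\le t.
\]
Let $c$ be the supremum of the parameters for which one of them is lc. It is attained on some $Y$, by Proposition~\ref{prop:local} for a finite set containing $c$. If $c=t$, then $\Bb_Y$ is lc by the choice of $\tau$.

Suppose that $c<t$. The lc places of $\Cc(Y,c)$ are exceptional, and their centres avoid the given open set. Extract one of them, $E$, and give it coefficient $1-\tau$. This adds a positive multiple of $v(E)$ to the log discrepancy of each $v$. So the new structure is lc, and its lc places are the old ones whose centres are not contained in the centre of $E$.

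By Proposition~\ref{prop:places}(2), finitely many such extractions give an lc structure $\Cc(Y',c)$ with no lc place. By Proposition~\ref{prop:places}(1), it stays lc when $c$ is increased slightly. This is a contradiction.
\end{proof}

\subsection{Increasing the parameter}
Step~4 below approximates the derivative of the volume in a canonical direction. For $K_X$ itself, approximations with this property were conjectured by Li and constructed by Trusiani \cite{Tru26}. We do not use that result.

\begin{thm}\label{thm:N}
We have $t^*=1$.
\end{thm}

\begin{proof}
For $d=1$ this follows from Lemma~\ref{lem:pos}. Let $d\ge2$ and put $c=2^{d-2}/\int_1^2\mu^{d-3}\,d\mu$. Let $t<t^*$ or $t=0$. It suffices to prove $\mathrm N\big(\frac{1+ct}{1+c}\big)$.

Let $\Bb$ and $S$ satisfy the hypotheses of $\mathrm N(t)$, and write $K_s=K_{\Bb(s)}$. We must show that $\sigma_S(G)=0$, where $G=K_1+cK_t$. For a good model $Y$ write $K'_s=K_{\Bb_Y(s)}$. Applying $\mathrm N(t)$ on a log resolution of $Y$ and pushing forward gives
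\begin{equation}\label{eq:sigma}
\sigma_S(K_t')=0.
\end{equation}

\smallskip\noindent\textbf{Step 1.} It suffices to show that, for every big $D$, the function
\begin{equation}\label{eq:monotone}
x\longmapsto\pos{D_x}\cdot G,\qquad D_x=D+xS,
\end{equation}
is non-decreasing on $[0,1]$. Indeed, $G$ is pseudo-effective by Lemma~\ref{lem:pos}. Take $D=H+yG$ with $H$ ample and integrate in $y$. We get
\[
\vol(H+yG+S)-\vol(H+yG)\ge\vol(H+S)-\vol(H)>0.
\]
If $\sigma_S(G)>0$, the left side vanishes for $y\gg0$ by (V1).

\smallskip\noindent\textbf{Step 2.} By continuity we may take $D$ rational. For a prime divisor $T$, the $x$ with $T\not\subset\Bp(D_x)$ form an interval, which is $[0,1]$ for almost all $T$. So it suffices to compare the values of \eqref{eq:monotone} at rational $a<b$ such that the prime divisors in $\Bp(D_x)$ are the same for all $x\in[a,b]$.

If $S$ is one of them, $\Pp(D_x)$ is constant and we are done. Otherwise raise their coefficients in $B$ to $1$. This affects neither \eqref{eq:sigma} nor the numbers $k_s(x)=\pos{D_x}\cdot K_s$. Log smoothness of $(X,B)$ is not used again.

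Choose a rational partition $(x_j)$ of $[a,b]$ and a divisible integer $m$. By Proposition~\ref{prop:lcmodel}, there is a good model $\pi\colon Y\to X$ that resolves all $|mD_{x_j}|$ and on which $\Bb_Y$ is lc. Put
\[
M_{x_j}=\pi^*D_{x_j}-\tfrac1m\operatorname{Fix}|m\pi^*D_{x_j}|,
\]
and interpolate linearly to get nef and big divisors $M_x$. They increase with $x$. For divisible $m$, the fixed parts are supported on $\lfloor B_Y\rfloor-S$. Hence $\frac d{dx}M_x=S+E_x$, where $E_x\ge0$ is supported on $\lfloor B_Y\rfloor-S$.

\smallskip\noindent\textbf{Step 3.} For $\eta>0$ and $\mu\in[1,2]$ put $Q_{x,\mu}=\mu M_x+\eta K_t'$. We claim that
\begin{equation}\label{eq:key}
\eta\int_1^2\Big[\pos{Q_{x,\mu}}\cdot K_1'\Big]_{x=a}^{b}\frac{d\mu}{\mu^2}
\ \ge\ 2^{d-1}\int_a^bM_x^{d-1}\cdot S\,dx-\frac1{2d}\Big[\vol Q_{x,2}\Big]_{x=a}^{b}.
\end{equation}
By continuity we may add a small ample divisor on $Y$ to the nef part. Proposition~\ref{prop:mmp} then divides $[a,b]\times[1,2]$ into finitely many polygons, each with a common semi-ample model $W$. On such a polygon, $\pos Q\cdot\Xi=Q_W^{d-1}\cdot\Xi_W$ for every divisor $\Xi$ on $Y$.

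The structure $(\Bb_Y,\frac\mu\eta M_x)$ is lc on $W$, and its canonical divisor $Q_W/\eta$ is nef. By Lemmas~\ref{lem:adj}(3) and~\ref{lem:compare}, the restriction of $(K_1'+\frac\mu\eta M_x)_W$ to each component of $E_{x,W}$ is pseudo-effective. The pushforward of $\Bb_Y$ to $W$ is also lc. If $S$ survives on $W$, then $K'_{t,W}|_S$ is pseudo-effective by \eqref{eq:sigma}, and hence so is $K'_{1,W}|_S$. Therefore, on $W$,
\begin{align*}
\partial_x(Q^{d-1}\cdot K_1')&=(d-1)\mu\,Q^{d-2}\cdot(S+E_x)\cdot K_1'\\
&\ge-(d-1)\frac{\mu^2}\eta\,Q^{d-2}\cdot E_x\cdot M_x=-\frac{\mu^2}\eta\,\partial_\mu(Q^{d-1}\cdot E_x).
\end{align*}
These intersection numbers are continuous across the walls, and $\pos{Q_{x,1}}\cdot E_x\ge0$. Integrating, we find that the left side of \eqref{eq:key} is at least $-\int_a^b\pos{Q_{x,2}}\cdot E_x\,dx$. On the other hand,
\[
\tfrac1{2d}\,\partial_x\vol Q_{x,2}=\pos{Q_{x,2}}\cdot(S+E_x).
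\]
Finally, $\pos{Q_{x,2}}\cdot S\ge2^{d-1}M_x^{d-1}\cdot S$ by \eqref{eq:sigma} and the monotonicity of restricted volumes. This proves \eqref{eq:key}.

\smallskip\noindent\textbf{Step 4.} Let $\eta\to0$. For each $\eta$, use (V2) to choose the partition and $m$ so that
\[
d\int_a^bM_x^{d-1}\cdot S\,dx\ge[\vol D_x]_a^b-o(\eta).
\]
This is possible because, between two partition points, $M_x^{d-1}\cdot S$ is at least the smaller of its two end values. Arrange also that, for $x=a,b$, we have $M_x^d=\vol D_x+o(\eta)$ and $M_x^{d-1}\to\pos{D_x}$.

Let $\xi=(\xi_0,\xi_1)$ range over a compact subset of $\{\xi_0>0,\ \xi_0+\xi_1>0\}$. Put $K_\xi=\xi_0K_0+\xi_1K_1$, and define $K'_\xi$ in the same way. By \eqref{eq:exact}, the inequality $A_{\Bb(s)}\ge a_W$ holds for all real $s\le1$ on a fixed log resolution. The divisors on $X$ have $a_W\ge0$. So there is a fixed exceptional divisor $I$ on a fixed model, which we may take to be dominated by $Y$, such that $K'_\xi\ge\pi^*K_\xi-I$. For $x=a,b$ we get
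\[
\vol\big(M_x+\eta(\pi^*K_\xi-I)\big)\le\vol(M_x+\eta K'_\xi)\le\vol(D_x+\eta K_\xi).
\]
Since $\pos{D_x}\cdot I=0$, (V2) gives
\[
\vol(M_x+\eta K'_\xi)=\vol D_x+d\eta\big(\xi_0k_0(x)+\xi_1k_1(x)\big)+o(\eta).
\]
Thus the concave functions $\eta^{-1}\big(\vol(M_x+\eta K'_\xi)^{1/d}-(\vol D_x)^{1/d}\big)$ of $\xi$ converge to a linear function. Their gradients therefore converge locally uniformly. In particular,
\[
\pos{Q_{x,\mu}}\cdot K_1'\longrightarrow\mu^{d-1}k_1(x)\qquad(x=a,b),
\]
uniformly in $\mu$. Divide \eqref{eq:key} by $\eta$ and pass to the limit. We obtain
\[
[k_1]_a^b\int_1^2\mu^{d-3}\,d\mu\ge-2^{d-2}[k_t]_a^b,
\]
which is the monotonicity of \eqref{eq:monotone}.
\end{proof}

\section{The gap for bigness}\label{sec:gap}

All results of Section~\ref{sec:models} now hold in dimension $d$ for every $t<1$. The following theorem completes the induction.

\begin{thm}\label{thm:gap}
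For each DCC set $\Gamma$ there is $\tau=\tau(d,\Gamma)>0$ with the following property. Let $\Bb\in\Gamma$ be lc of dimension $d$, with $K_\Bb$ big over $U$. If $\Bb\ge\Bb'\ge\Bb^{1-\tau}$, then $K_{\Bb'}$ is big over $U$.
\end{thm}

By a \emph{Mori fibre space} we mean a $K_X$-negative extremal contraction of fibre type from a good variety.

\begin{lem}\label{lem:mfs}
Let $X$ be good, and let $\Bb$ be lc with $\Mm=0$ and $K_\Bb$ not pseudo-effective over $U$. Let $s<1$. Then there are a birational contraction $X\dashrightarrow X'$ and a Mori fibre space $X'\to Z$, both over $U$, such that $\Bb^s_{X'}$ is lc and its canonical divisor is anti-ample over $Z$.
\end{lem}

\begin{proof}
Let $N$ be $2d+1$ times the pullback of a very ample divisor on $U$, and let $H$ be ample on $X$. Fix $\theta<1$ with $\theta\Bb\ge\Bb^s$. Put $L=K_\Bb+N+rH$, with $r$ slightly above the pseudo-effective threshold $r_0>0$. Let $W$ be a semi-ample model of $L$. It maps to $U$ by Lemma~\ref{lem:relative}.

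The divisor $(1-\theta)(K_W+N)+\theta L_W$ is the canonical divisor of the lc structure $(\theta\Bb,N+\theta rH)_W$. If it were pseudo-effective, Corollary~\ref{cor:mono} would make $L_W-(1-\theta)rH_W$ pseudo-effective. Then $\vol L\ge((1-\theta)r_0)^d\vol H$, which is false for $r$ near $r_0$.

Run the $(K_W+N)$-MMP, first over the ample model of $L_W$ and then with scaling of $L_W$. By \cite[Corollary~1.4.2]{BCHM10}, it ends with a Mori fibre space $X'\to Z$. By the bound on lengths of extremal rays, all contractions are over $U$. For some $\theta'\in[\theta,1)$, the map $W\dashrightarrow X'$ is non-positive for $(1-\theta')(K_W+N)+\theta'L_W$, and this divisor becomes numerically trivial over $Z$. So $\theta'\Bb_{X'}$ is lc, with canonical divisor $\equiv_Z-\theta'rH_{X'}$. We conclude by Lemma~\ref{lem:compare} and Corollary~\ref{cor:mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
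By Proposition~\ref{prop:lcmodel} and Corollary~\ref{cor:mono}, we may assume that $X$ is good and $\Bb'=\Bb^{1-\tau}$. If $K_{\Bb'}$ is not big over $U$, then $K_{\Bb^s}$ is not pseudo-effective over $U$ for $s<1-\tau$. Otherwise a convex combination with a small multiple of $K_\Bb$ would be the big canonical divisor of a structure $\le\Bb'$.

Suppose that the theorem fails. Lemma~\ref{lem:mfs} and Proposition~\ref{prop:local} give a \emph{bad sequence}. By this we mean a sequence of Mori fibre spaces $X\to Z$ of dimension $d$, lc structures $\Bb\in\Gamma$ and numbers $s\to1$, such that $K_\Bb$ is ample and $K_{\Bb^s}$ is anti-ample over $Z$. We suppress the index and pass to subsequences freely. We may lower $s$ as long as $s\to1$. Choose a bad sequence whose fibre dimension $n$ is minimal.

\smallskip\noindent\textbf{Step 1.} In a bad sequence, the general fibres are not $\epsilon$-lc for a fixed $\epsilon>0$. In particular $n\ge2$.

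Otherwise they are bounded, by BAB \cite[Theorem~1.1]{Bir21}. Take a general complete intersection curve in a general fibre on which $-K_X$ has bounded degree $a$. We may assume that $a$ is constant. Let $q$, $\beta$, $\gamma$ be the degrees of $K_\Ff$, $B^{\rm ninv}$, $B^{\rm inv}$. Then $q\in\mathbb Z$, and $\beta,\gamma$ lie in a DCC set. With $\lambda=\frac t{1-t}$ and $\lambda'=\frac{st}{1-st}$, we have
\begin{equation}\label{eq:degrees}
\beta+\gamma+\lambda(q+\beta)>a>s(\beta+\gamma)+\lambda'(q+s\beta).
\end{equation}
Corollary~\ref{cor:mono} gives $s(\beta+\gamma)<a$. Lemma~\ref{lem:pos}, applied with a slightly smaller boundary, gives $q+\beta\ge0$, with strict inequality if $\beta>0$. So $q+\beta$ and the left side of \eqref{eq:degrees} lie in DCC sets. In particular the left side is bounded away from $a$.

If $q+\beta=0$, then $q=\beta=0$. Otherwise $q+\beta$ is bounded away from zero, so $(q+s\beta)/(q+\beta)\to1$. Then $\lambda'$ is bounded, and $\lambda'/\lambda\to1$. In both cases the ratio of the outer terms of \eqref{eq:degrees} tends to $1$, a contradiction.

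\smallskip\noindent\textbf{Step 2.} By Step~1, after lowering $s$, there is a divisor $E$, horizontal over $Z$, with $A_X(E)<\min\{\eta_d,(1-s)^2\}$. Its extraction $Y$ is of Fano type over $Z$. Let $\Cc$ be the crepant pullback of $\Bb^s$. Since $e_{st}(E)\ge1-s$, Lemma~\ref{lem:compare}(2) shows that $E$ has coefficient at least $s$ in $\Cc$. So $\Cc\ge(\Bb_Y)^s$.

Run a $(-E)$-MMP over $Z$. It ends with a Mori fibre space $X'\to Z'$ on which $E$ is relatively ample. The divisor $-K_\Cc$ is nef and big over $Z$. So $\Cc_{X'}$ is lc by the negativity lemma, and its canonical divisor is anti-ample over $Z'$. The same then holds for $(\Bb_{X'})^s$. By Proposition~\ref{prop:local}, $\Bb_{X'}$ is lc. Its canonical divisor is ample over $Z'$, because $K_{\Bb_Y}$ is big over $Z$.

We have obtained another bad sequence, whose boundary has a horizontal component of coefficient $1$. By the minimality of $n$, the map $Z'\to Z$ is birational.

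\smallskip\noindent\textbf{Step 3.} We may now assume that $\lfloor B\rfloor$ has a horizontal component $S$. Apply Step~2 again. Suppose that $S$ is contracted on $X'$. Then $Z'=Z$, and $X$ and $X'$ differ in codimension one only by $S$ and $E$. Both have coefficient $1$ and both structures are lc. The negativity lemma, applied in both directions, gives $\overline{K_\Bb}=\overline{K_{\Bb_{X'}}}$. Both divisors are ample over $Z$, so $X=X'$. This is absurd.

Thus we may assume that $\lfloor B\rfloor$ has two horizontal components $S$ and $E$. In $\Bb^s$, replace their coefficients $(s,s)$ by $(1,2s-1)$ or by $(2s-1,1)$. The average of the two canonical divisors is $K_{\Bb^s}$. So one of them, say the first, is anti-ample over $Z$.

Let $\Bb'$ be $\Bb^{2s-1}$ with the coefficient of $S$ restored to $1$. By Corollary~\ref{cor:mono}, $K_{\Bb'}$ is anti-ample over $Z$. But $\Bb|_S$ is lc with relatively ample canonical divisor. By Lemma~\ref{lem:dccadj} and the theorem in dimension $d-1$, the divisor $K_{\Bb'}|_S$ is big over $Z$. This contradicts $n\ge2$.
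\end{proof}

\section{Birational boundedness}\label{sec:bir}

From now on the given foliations are ordinary. With Theorem~\ref{thm:gap} available, the argument is close to \cite[\S\S9--10]{CLSS26}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:lcmodel}, we may assume that $X$ is good. Take $\tau$ from Theorem~\ref{thm:gap}. Choose an integer $p$ such that $\gamma^\flat=\lfloor p\gamma-1\rfloor/p\ge(1-\tau)\gamma$ for all non-zero $\gamma\in\Gamma$. For a good model $Y$ with $\Bb_Y$ lc, let $\Bb_Y^\flat$ be obtained by applying $\flat$ to $t$ and to the non-zero coefficients of $B_Y$. Its canonical divisor is big, and has volume at most $C$ by Corollary~\ref{cor:mono}. Since $\Bb_Y^\flat(t)$ is lc and $t-t^\flat\ge1/p$, we have
\[
A_{\Bb_Y^\flat}\ge\tfrac1pA_{Y,B_Y^\flat}.
\]
The pair $(Y,B_Y^\flat)$ is klt, so Proposition~\ref{prop:mmp} applies.

\smallskip\noindent\textbf{Step 1.} We prove effective birationality. Choose $Y$ to contain the finitely many divisors with $A_{X,B_X^\flat}<1$. Let $W$ be a semi-ample model of $K_{\Bb_Y^\flat}$, with induced structure $\Cc$. These divisors have $A_\Cc\ge1/p^2$. The negativity lemma gives $\overline{K_\Cc}\le\overline{K_{\Bb_X^\flat}}$, so all other divisors have $A_\Cc\ge1/p$. By Lemma~\ref{lem:compare}(2), $W$ is $\epsilon$-lc with $\epsilon=\min\{\eta_d,1/p^2\}$.

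The divisor $p^2K_\Cc$ is integral, nef and big, and $p^2K_\Cc-K_W$ is pseudo-effective by Lemma~\ref{lem:pos}. Under these conditions, \cite[Theorem~1.1]{Bir23} says that a multiple depending only on $d$ and $\epsilon$ defines a birational map. So $|mK_{\Bb_X^\flat}|$ is birational for some $m=m(d,\Gamma)$.

\smallskip\noindent\textbf{Step 2.} Let $Z$ be the normalization of the image and $H$ the hyperplane class. Then $H^d\le m^dC$, so $(Z,H)$ is bounded. Choose a new $Y$ that maps to $Z$. By Lemma~\ref{lem:relative}, the divisor $Q=K_{\Bb_Y^\flat}+(2d+1)H$ has a semi-ample model $W'$ that maps to $Z$. Hence
\[
Q_Z\cdot H^{d-1}=Q_{W'}\cdot H^{d-1}\le\vol(Q+H)\le\big(1+(2d+2)m\big)^dC.
\]
Let $\Delta$ be the pushforward of $B_Y^\flat$ to $Z$. We have $K_Z\cdot H^{d-1}\ge-(d+1)H^d$, and $(K_{\Ff_Z}+\Delta^{\rm ninv})\cdot H^{d-1}\ge0$ by Lemma~\ref{lem:pos}. The numbers $t^\flat$, $1-t^\flat$ and the non-zero coefficients of $\Delta$ are at least $1/p$. So the degrees of $\Supp\Delta$ and $K_{\Ff_Z}$ are bounded.

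Saturated subsheaves of $T_Z$ of bounded degree form a bounded family, by Grothendieck's lemma \cite[Lemma~1.7.9]{HL10}. So the triples $(Z,\Ff_Z,\Supp\Delta)$ are bounded. By construction, $\Supp\Delta$ contains the transform of $B$ and all divisors exceptional over $X$.
\end{proof}

\section{Volumes in families}\label{sec:fam}

Fix $0<t<t^+<1$.

\subsection{Reduction to toroidal divisors}
Let $(W,D)$ be log smooth with $D$ reduced, and let $\Ff^D=\Ff\cap T_W(-\log D)$. Where $\ii_W$ is invertible, $\Ff^D$ is a subbundle. Call such a point \emph{tame} if, near it, the rank of $\Ff^D\to T_W$ is constant along the stratum through it.

\begin{lem}\label{lem:tame}
If $E$ is non-invariant and the general point of its centre on $W$ is tame, then $o(E)=E(\ii_W)$.
\end{lem}

\begin{proof}
Take a general point of $E$, with image $p\in W$. Let $D=\{x_1\cdots x_l=0\}$ near $p$, with remaining coordinates $z$. Rescale $\omega$ to be a nowhere vanishing logarithmic form. By integrability, $d\omega=\vartheta\wedge\omega$ for a logarithmic $1$-form $\vartheta$.

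Since $E=\{y=0\}$ is non-invariant, $y^{-o(E)}\omega$ is regular and non-vanishing at its general point, and $\Ff$ has a regular section $\partial$ with $\partial y=1$. Hence $\vartheta(y\partial)=o(E)$ along $E$. The field $y\partial$ maps to the element $\sum E(x_j)x_j\partial_{x_j}$ of the fibre $\Ff^D_p$, which is zero in $T_pW$. By tameness, this element extends to a section $\zeta$ of $\Ff^D$ with
\[
\zeta\equiv\sum_j\phi_j(z)\,x_j\partial_{x_j}\pmod{x_1,\dots,x_l}.
\]
On the fibre $\Omega^1_W(\log D)_p$, the Lie derivative $L_\zeta$ sends $d\log x_j$ to $d\phi_j$ and $dz_i$ to $0$. So it is nilpotent there, and on all exterior powers. But $L_\zeta\omega=\vartheta(\zeta)\omega$. Therefore $o(E)=\vartheta(\zeta)(p)=0$.
\end{proof}

Let $(\mathcal Z,\Gg,\mathcal D)\to T$ be a family of foliated projective varieties with reduced divisors, over an irreducible base. For a closed point $s$, or the geometric generic point $s=\bar\eta$, put $\Dd_s=(Z_s,\Gg_s,D_s)(t)$. The preceding sections apply to $\Dd_{\bar\eta}$, because its ground field is isomorphic to $\mathbb C$.

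\begin{prop}\label{prop:toroidal}
Replace $T$ by a smooth variety \'etale over it, and replace $\mathcal Z$ by a model, adding the exceptional divisors to $\mathcal D$. This can be done so that there is a log resolution $(\mathcal W,\mathcal D_{\mathcal W})$, log smooth over $T$, whose strata have irreducible fibres, and so that the following hold for all $s$.
\begin{enumerate}
\item $Z_s$ is klt. The divisors $K_{Z_s}$, $K_{\Gg_s}$ and the components of $D_s$ are restrictions of $\Qq$-Cartier divisors on $\mathcal Z$. The structure $\Dd_s(t^+)$ is lc, and $K_{\Dd_s}=L|_{Z_s}$ for a fixed divisor $L$.
\item Every divisor $E$ with $A_{\Dd_s}(E)<e_t(E)$ is toroidal over $(W_s,D_{W_s})$.
\item The Newton polyhedra of $\ii_{W_s}$ along the strata do not depend on $s$.
\end{enumerate}
\end{prop}

\begin{proof}
We make all constructions on the geometric generic fibre and spread them out. By Proposition~\ref{prop:lcmodel}, we may assume that $Z_{\bar\eta}$ is good and $\Dd_{\bar\eta}(t^+)$ is lc. Take $\tau$ from Proposition~\ref{prop:local} for $\{t^+\}$. The structure $\Dd_{\bar\eta}(t^+)^{1-\tau}$ has no lc place. So by Proposition~\ref{prop:places}(1), the left side of \eqref{eq:sandwich} for it is non-negative on some log resolution.

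This says that a classical sub-pair, with an ideal, is lc. That condition passes to general fibres. By \eqref{eq:sandwich}, all $\Dd_s(t^+)^{1-\tau}$ are lc after shrinking $T$. Proposition~\ref{prop:local}, applied on a small $\Qq$-factorialization, gives (1). It follows that
\begin{equation}\label{eq:A0}
A_{\Dd_s}\ge(1-t/t^+)A_{Z_s,D_s}\ge0.
\end{equation}

For (2), construct a tower of log resolutions $(W_j,D_j)$, $0\le j\le n$. We require that $\ii_{W_j}$ become invertible on $W_{j+1}$. For each stratum whose general point is tame, we also require that the closure of its non-tame locus pull back to a union of components of $D_{j+1}$. After shrinking $T$, the tower restricts to each fibre, the non-tame points of the fibres lie in the restricted loci, and (3) holds for every $W_j$.

Suppose that $A_{\Dd_s}(E)<1$. The integers $\alpha_j=A_{W_j,D_j}(E)\ge0$ are non-increasing, and $\alpha_0$ is bounded by \eqref{eq:A0}. So for $n$ large, independently of $E$ and $s$, we have $\alpha_{j-1}=\alpha_j=\alpha_{j+1}$ for some $j$.

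The first equality says that the logarithmic Jacobian of $W_j\to W_{j-1}$ is a unit at the centre of $E$. So $\ii_{W_j}$ is invertible there. If this centre were not tame, the centre on $W_{j+1}$ would lie on a component of $D_{j+1}$ whose image in $W_j$ is not a stratum. That component has positive log discrepancy for $(W_j,D_j)$, which would force $\alpha_{j+1}<\alpha_j$. So the centre is tame.

Since $\Dd_s$ is lc and $\ii_{W_j}$ is invertible at the centre, $a_{W_j}(E)\ge0$. By \eqref{eq:exact} and Lemma~\ref{lem:tame}, $A_{\Dd_s}(E)\ge e_t(E)\alpha_j$. If $E$ is not toroidal over $W_n$, then $\alpha_j\ge\alpha_n\ge1$. So $W_n$ has the required property.
\end{proof}

\subsection{Deformation invariance}
Keep this set-up. The toroidal divisors of all fibres are indexed by one countable set $\mathcal N$. We write $\nu_s$ for the divisor given by $\nu\in\mathcal N$ on the fibre over $s$. By (3), $A(\nu)=A_{\Dd_s}(\nu_s)$ does not depend on $s$. Put $e(\nu)=e_t(\nu_{\bar\eta})$. Then $e_t(\nu_s)=e(\nu)$ on a dense open set, but this set depends on $\nu$.

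For a finitely supported function $g\colon\mathcal N\to\Rr_{\ge0}$, let $L_s(g)$ be the pullback of $L|_{Z_s}$ minus $\sum g(\nu)\nu_s$, on a toroidal model. Call $g$ \emph{admissible} if $A(\nu)+g(\nu)\le e(\nu)$ whenever $g(\nu)>0$.

\begin{prop}\label{prop:invariance}
If $g$ is admissible, then $\vol L_s(g)$ does not depend on $s$.
\end{prop}

\begin{proof}
Fix a closed point $0\in T$. By semicontinuity it suffices to show that $\vol L_{\bar\eta}(g)\ge\vol L_0(g)$, and we may assume that $L_0(g)$ is big. Restrict the family to a smooth curve $C$ through $0$ and a very general point, with local parameter $u$ at $0$.

\smallskip\noindent\textbf{Step 1.} For small $\delta>0$, let $\Pp_0$ be the positive part of $L_0(g)$ minus the pullback of $\delta D_{W_0}$. Let $v_0$ be the volume of this divisor. For $F$ over $Z_0$ put $A'(F)=\kappa_t(F)-\Pp_0(F)$. Then
\[
A'(F)\ge A_{\Dd_0}(F)+\delta F(D_{W_0}),\qquad A'(\nu_0)\ge A(\nu)+g(\nu).
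\]
In particular $\Sigma=\{\nu:A'(\nu_0)<e(\nu)\}$ is finite.

Take a smooth toroidal model $V$ of the total space that contains $\Sigma$ and the support of $g$, and compactify it to a log smooth pair. Define a structure $\Cc$ on $V$ with foliation $\Gg$ and parameter $t$. Give the fibre $S=V_0$ coefficient $1$. Give each toroidal divisor $\nu$ on $V$ the coefficient $b_\nu$ with
\[
e(\nu)(1-b_\nu)=\min\{e(\nu),A'(\nu_0)\}.
\]
We use the forms of the family, wedged with $du/u$. Adjunction to $S$ then gives back the functions $\kappa_t$ and $e_t$ of $\Dd_0$.

By Proposition~\ref{prop:toroidal}(3), $\ii_V$ is invertible at the generic points of $S$ and of the $\nu_0$ with $\nu\in\Sigma$. So $\Cc$ is lc there. By Proposition~\ref{prop:lcmodel}, there is a good model $\mathcal X\to V$, an isomorphism at these points, with $\Cc_{\mathcal X}$ lc. Let $H$ be ample on $\mathcal X$ and put $Q_r=K_{\Cc_{\mathcal X}}+rH$. Since $g$ is admissible, the volume of $Q_0$ on the generic fibre is at most $\vol L_{\bar\eta}(g)$. It suffices to show that $Q_r$ has volume at least $v_0$ on the generic fibre for all $r>0$.

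\smallskip\noindent\textbf{Step 2.} Call $r$ \emph{regular} if neither $S$ nor any $\nu_0$ with $\nu\in\Sigma$ lies in $\Bp(Q_r/C)$. The regular $r>0$ form an interval $(r_0,\infty)$. For regular $r$, Proposition~\ref{prop:mmp} and Lemma~\ref{lem:relative} give a semi-ample model $\mathcal Y$ of $Q_r$ over $C$. It is isomorphic to $\mathcal X$ outside $\Bp(Q_r/C)$. Let $R_r=Q_{r,\mathcal Y}|_S$. We claim that
\begin{equation}\label{eq:restr}
\overline{R_r}\ge\Pp_0+r\overline{H|_S},\quad\text{with equality at $\nu_0$ for $\nu\in\Sigma$}.
\end{equation}
Since $Q_{r,\mathcal Y}$ is nef over $C$, this gives generic volume at least $R_r^{\dim S}\ge v_0$.

Let $A^S$ be the log discrepancy obtained by adjunction from $(\Cc_{\mathcal X},rH)$ on $\mathcal Y$. By the negativity lemma, it suffices to check that $A^S(F)\le A'(F)$ for the prime divisors $F$ on the normalization of $S\subset\mathcal Y$, with equality in the stated cases.
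\begin{itemize}
\item If $F$ is not toroidal, then $A^S(F)\le e_t(F)\le A'(F)$ by Proposition~\ref{prop:toroidal}(2).
\item If $F=\nu_0$ with $\nu\in\Sigma$, then $\mathcal Y$ agrees with $V$ near $F$. So $A^S(F)=e(\nu)(1-b_\nu)=A'(F)$.
\item If $F=\nu_0$ with $\nu\notin\Sigma$, we need $A^S(F)\le e(\nu)$. Take $k$ as in Lemma~\ref{lem:adj}(2). If $k\le0$, then $A^S(F)\le1-t$. If $k=1$, then $e(\nu)=1$ by the next step.
\end{itemize}

\smallskip\noindent\textbf{Step 3.} Suppose that $F=\nu_0$ and $k=1$. No other branch of the fibre passes through $F$. So $u$ is an invariant coordinate on the local smooth cover of $\mathcal Y$, and this quasi-\'etale cover is trivial. At a general point of $F$, the foliation is regular and transverse to $F$ in $S$. So it has local first integrals $u,h_1,\dots,h_q$ that define it, with $dh_1\wedge\dots\wedge dh_q|_F\ne0$.

Now take a toroidal model containing the horizontal divisor $\nu$. Choose coordinates $(x,z,u)$ at the corresponding point of $F$, with $\nu=\{x=0\}$. The rational map to $\mathcal Y$ is defined along $\{u=0,\ x\ne0\}$. So each $h=h_j$ has an expansion
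\[
h=\sum_{n\ge0}h^{(n)}u^n,\qquad h^{(n)}\in\mathbb C\{x,z\}[1/x],
\]
with $h^{(0)}$ holomorphic.

By Proposition~\ref{prop:toroidal}(3), the foliation is here a subbundle of the relative logarithmic tangent bundle. Since $F$ is non-invariant in $S$, it has a section $x\partial+u\zeta$. Here $\partial$ is a regular field in $(x,z)$ with $\partial x=1$, and $\zeta$ is regular with $\zeta u=0$. This section kills $h$. By induction on $n$, the function $x\partial h^{(n)}$ is holomorphic. As $x\partial$ preserves the order of a pole along $x=0$, the function $h^{(n)}$ is holomorphic too.

Thus $dh_1\wedge\dots\wedge dh_q\wedge du$ is a regular formal form that defines the foliation, and its restriction to $\{x=0\}$ is non-zero. So $\nu$ is non-invariant, and $e(\nu)=1$.

\smallskip\noindent\textbf{Step 4.} It remains to show that $r_0=0$. Suppose that $r_0>0$. By Step~2 and continuity, $Q_{r_0}$ is big over $C$. By Proposition~\ref{prop:mmp}, one model $\mathcal Y$ works for all $r\ge r_0$ near $r_0$. So \eqref{eq:restr} holds at $r_0$.

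Since $H$ is ample, it follows that $R_{r_0}$ is big and that $\nu_0\not\subset\Bp(R_{r_0})$ for $\nu\in\Sigma$. Near the generic points of $S$ and of these $\nu_0$, the fibre of $\mathcal Y\to C$ is $S$. So the map from $\mathcal Y$ to the ample model of $Q_{r_0}$ over $C$ is quasi-finite at these points. By Zariski's main theorem it is an isomorphism there. Hence $r_0$ is regular, a contradiction.
\end{proof}

\section{DCC for volumes and boundedness}\label{sec:dcc}

Fix $t\in(0,1)$ and a DCC set $\Gamma$. Let $\Bb_i\in\Gamma$ be a sequence of lc structures of dimension $d$ with parameter $t$, whose volumes are positive and bounded.

By Theorem~\ref{thm:A}, a subsequence is birational to fibres $\Dd_{s_i}$ of one family. By Noetherian induction, we may assume that every dense open subset of $T$ contains almost all $s_i$. We may also assume that the family is as in Proposition~\ref{prop:toroidal}. Let $b_i(E)$ be the coefficient of $E$ in $B_i$ if $E$ is on $X_i$, and $1$ otherwise. Every divisor on $Z_{s_i}$ with $b_i>0$ lies in $D_{s_i}$.

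Since $\Bb_i$ is lc, a rational function $\varphi$ is a section of $mK_{\Bb_i}$ exactly when
\[
E(\varphi)+m\kappa_t(E)\ge m\,e_t(E)(1-b_i(E))\quad\text{for all }E.
\]
Such a $\varphi$ is a section of $mL|_{Z_{s_i}}$. For sections of that divisor, the conditions at non-toroidal $E$ are automatic, by Proposition~\ref{prop:toroidal}(2). Hence
\begin{equation}\label{eq:gi}
\Pp(K_{\Bb_i})=\Pp(L_{s_i}(g_i)),\qquad g_i(\nu)=\max\big\{0,\ e_t(\nu_{s_i})(1-b_i(\nu_{s_i}))-A(\nu)\big\}.
\end{equation}
The function $g_i$ has finite support, but it need not be admissible.

\begin{prop}\label{prop:limit}
After passing to a subsequence, there is an admissible $g$ such that $g\le g_i$ for all $i$, and
\[
\vol(K_{\Bb_i})\le\vol L_{\bar\eta}(g)=\lim_j\vol(K_{\Bb_j}).
\]
\end{prop}

\begin{proof}
The log discrepancies of $\Dd_s(0)$ and $\Dd_s(1)$ have bounded denominators. By \eqref{eq:A0}, $A$ therefore takes only finitely many values below $1$. So all $g_i(\nu)$ lie in a closed set $J\subset[0,1]$ that satisfies the ascending chain condition.

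By a diagonal argument, we may assume that for each $\nu$ the sequence $g_i(\nu)$ is eventually non-increasing, with limit $g_\infty(\nu)\in J$. For fixed $\nu$ we have $e_t(\nu_{s_i})=e(\nu)$ for large $i$. So $g_\infty(\nu)>0$ implies $A(\nu)+g_\infty(\nu)\le e(\nu)$.

Write $\nu'\le\nu$ if both lie in one cone and each weight of $\nu'$ is at most the corresponding weight of $\nu$. Then $\nu'\le\nu$ on effective divisors of $W_s$. By Dickson's lemma, every subset of the product of $\mathbb N^l$ with a well-ordered set has finitely many minimal elements. So there is a finite set $\Sigma\subset\mathcal N$ such that for each $\nu$ some $\nu'\in\Sigma$ satisfies $\nu'\le\nu$ and $g_\infty(\nu')\ge g_\infty(\nu)$.

Let $g$ equal $g_\infty$ on $\Sigma$ and $0$ elsewhere. It is admissible, and $g\le g_i$ for large $i$. Proposition~\ref{prop:invariance} gives
\[
\vol(K_{\Bb_i})\le\vol L_{s_i}(g)=\vol L_{\bar\eta}(g).
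\]

Let $\delta>0$. Only finitely many $\nu$ have $\delta\nu(\mathcal D_{\mathcal W})<1$. So for large $i$ we have $g_i(\nu)\le g_\infty(\nu)+\delta\nu(\mathcal D_{\mathcal W})$ for all $\nu$. By the choice of $\Sigma$, every section of a multiple of $L_{s_i}(g)-\delta D_{W_{s_i}}$ is then a section of the same multiple of $L_{s_i}(g_i)$. Here $D_{W_{s_i}}$ is pulled back to the toroidal model. By semicontinuity,
\[
\liminf_i\vol(K_{\Bb_i})\ge\vol\big(L_{\bar\eta}(g)-\delta D_{W_{\bar\eta}}\big).
\]
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that the numbers $v_i=\vol\big(\frac1{1-t_i}K_{\Bb_i}\big)$ are strictly decreasing. We may assume that $t_i$ is non-decreasing, with limit $t\le t_0$. The case $t=0$ is \cite[Theorem~1.3]{HMX14}, so let $t>0$.

By Proposition~\ref{prop:lcmodel}, we may assume that $X_i$ is good and $\Bb_i(t)$ is lc. Put $w_i=\vol\big(\frac1{1-t}K_{\Bb_i(t)}\big)$. Then $v_i\le w_i$ by Corollary~\ref{cor:mono}. By Theorem~\ref{thm:gap}, $K_{\Bb_i((1-\tau)t)}$ is big for a fixed $\tau>0$. For large $i$, the divisor $K_{\Bb_i}$ is a convex combination of this divisor and $K_{\Bb_i(t)}$, and the weight of the latter tends to $1$. So $v_i/w_i\to1$.

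By Proposition~\ref{prop:limit}, along a subsequence, $v_i\le w_i\le\lim w_j=\lim v_j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
It suffices to show that every sequence has a subsequence whose ample models exist and are bounded.

(1) Take $g$ from Proposition~\ref{prop:limit}, so that $\vol L_s(g)=v$ for all $s$. Fix an index $j$. Since $\Bb_j$ is klt, there is $\delta\in(0,1-t)$ with $A_{\Bb_j}\ge\delta$ on the components of $D_{s_j}$. Let $g'=\max\{g,\delta\}$ on the components of $\mathcal D$, and $g'=g$ elsewhere. It is admissible, because $A=0$ on these components.

The sections of multiples of $K_{\Bb_j}$ satisfy the conditions imposed by $g'$. So $\vol L_{s_j}(g')=v$. By Proposition~\ref{prop:invariance}, this holds on every fibre. Now (V1) and \eqref{eq:gi} give
\[
\Pp(K_{\Bb_i})=\Pp(L_{s_i}(g))=\Pp(L_{s_i}(g'))\quad\text{for all }i.
\]

We show that $L_{\bar\eta}(g')$ has an ample model. Let $\Pp$ be its positive part. Choose a good model $Y$ of $Z_{\bar\eta}$ that contains the support of $g'$ and on which $\Dd_{\bar\eta}(t^+)_Y$ is lc. Define $\Cc$ from $(\Dd_{\bar\eta})_Y$ by giving each boundary component $E$ the coefficient $b_E$ with
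\[
e_t(E)(1-b_E)=\min\{e_t(E),\ \kappa_t(E)-\Pp(E)\}.
\]
Then $\Pp(K_\Cc)=\Pp$, since $g'$ is admissible. By \eqref{eq:A0},
\[
\kappa_t(E)-\Pp(E)\ge A_{\Dd_{\bar\eta}}(E)+\delta E(D_{\bar\eta})>0.
\]
So all $b_E<1$, and $\Cc(0)$ is klt. As $\Cc(t^+)$ is lc, we get $A_\Cc\ge\delta_0A_Y$ for some $\delta_0>0$. Proposition~\ref{prop:mmp} gives the ample model.

On a common resolution, $L_{\bar\eta}(g')$ is the pullback of an ample divisor plus an effective exceptional divisor. This description spreads out after an \'etale base change. So for large $i$, the ample model of $K_{\Bb_i}$ is a fibre of one family of foliated varieties. Each component of its boundary either comes from $D_{s_i}$ or is exceptional over $Z_{s_i}$. So the boundaries are bounded too.

(2) We may assume that $\epsilon\le1-t$. In \eqref{eq:gi} we may raise $g_i$ to at least $\epsilon$ on the components of $\mathcal D$. Then the condition at any other $\nu$ is redundant if $A(\nu)+\epsilon\nu(\mathcal D)\ge1$. By \eqref{eq:A0}, and since $Z_s$ is klt, this holds for all but finitely many $\nu$.

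So we may take all $g_i$ to be supported on one finite set. They take finitely many values because $\Gamma$ is finite. Along a subsequence, $g_i$ is constant and hence admissible. By Proposition~\ref{prop:invariance} the volumes are then constant, and (1) applies.
\end{proof}

\section{Further discussions}\label{sec:disc}

Three natural statements are not proved here.

First, Theorem~\ref{thm:C}(1) is limited to klt structures. For lc structures with ample canonical divisor and fixed volume, Proposition~\ref{prop:limit} still exhibits a subsequence of the $X_i$ as ample models of fibres of one family. What is missing is an ample model of the generic fibre. The analogous boundedness statement holds for pairs \cite{HMX18} and fails for generalized pairs \cite{BH22}.

Second, Theorem~\ref{thm:A} allows the parameters to accumulate at $1$, but Theorem~\ref{thm:B} does not. The restriction comes from \eqref{eq:A0}, which controls the height of the tower in Proposition~\ref{prop:toroidal}.

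Third, nef parts appear here only as a tool. For algebraically integrable foliations, \cite[Theorem~10.1]{CLSS26} also allows a nef part in the statement of birational boundedness.

\end{document}
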